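# Subexponential Identity Testing of Multilinear Bounded-Read Determinants

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study black-box identity testing of determinants $\det(A_0+x_1A_1+\dots+x_nA_n)$ in which $A_1,\dots,A_n$ have rank at most $k$. This model contains the sums of $k$ read-once algebraic branching programs considered by Jansen, Qiao and Sarma [1]. It also contains read-once determinants, which motivated their work. For constant $k$, and over any field, we obtain explicit hitting sets of size $\exp(O(2^{8\sqrt{\log n}}))=2^{n^{o(1)}}$ for:

1. all multilinear polynomials computed by such determinants, in particular by read-$k$ algebraic branching programs;
2. all multilinear factors of such determinants, in particular the Pfaffians of linear matroid parity;
3. all sums of a constant number of these polynomials, in particular sums of $k$ read-once determinants.

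The proof uses one property of determinants, which we call *tameness*: the coefficients with respect to any set $J$ of variables have transcendence degree polynomial in $|J|$. Our main technical result is that the monomials of a tame polynomial cannot form a good error-correcting code.

## 1 Introduction

The polynomial identity testing problem (PIT) asks whether a succinctly described polynomial is zero. Efficient deterministic algorithms for general circuits would imply lower bounds [2], so most work concerns restricted models. A natural restriction is to bound the number of times each variable is read.

Shpilka and Volkovich [3] treated sums of $k$ read-once formulas. Jansen, Qiao and Sarma [1] extended this to sums of $k$ read-once algebraic branching programs (RO-ABPs), with a hitting set of size $n^{O(k+\log n)}$. They presented their work as a step towards read-once determinants, and hence towards matching.

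The subject has since developed in two directions. The first allows several reads but keeps an acyclic model. Hitting sets of polynomial size are known for read-once formulas [4]. Quasi-polynomial ones are known for multilinear read-$k$ formulas [5] and for sums of a constant number of read-once oblivious ABPs [6]. For read-$k$ oblivious ABPs, the test of [7] takes time $2^{\tilde O(n^{1-1/2^{k-1}})}$ and must be told the order of the reads.

The second direction allows determinants but keeps a single read. Fenner, Gurjar and Thierauf [8] and Gurjar and Thierauf [9] gave quasi-polynomial hitting sets for read-once determinants. Svensson and Tarnawski [10] did so for the Tutte matrix of a graph. Recently Chatterjee, Ghosh, Gurjar, Raj and Thierauf placed bipartite matching in NC by a non-black-box method (see [11]). A sum of two read-once determinants has a polynomial time non-black-box test [12].

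This paper treats determinants with several reads. The hitting sets of [8, 9, 10] rely on a description of the polytope of monomials. With several reads, different terms of the determinant can cancel, and those descriptions do not apply. We know of no published hitting set of size $2^{n^{o(1)}}$ even for sums of two read-once determinants, or for linear matroid parity.

### 1.1 Results

A *read-$k$ determinant* is a polynomial $\det(A_0+\sum_i x_iA_i)$, where the $A_i$ are square matrices over a field $\mathbb F$ and $\operatorname{rank}A_i\le k$ for $i\ge1$. The dimension of the matrices is unrestricted. This includes the model of [13], in which each variable occupies at most $k$ entries. It also includes every ABP in which each variable labels at most $k$ edges, since an ABP with adjacency matrix $N$ computes, up to sign, a minor of $I-N$.

A *hitting set* for a class is a set of points containing a nonzero of each nonzero polynomial in the class. If $\mathbb F$ is small, the points may lie in an extension. Logarithms are to base 2, and $n\ge2$.

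**Theorem 1.** *Fix $k$ and $s$. Over any field there is an explicit hitting set of size $\exp(O(2^{8\sqrt{\log n}}))$ for the $n$-variate polynomials $f_1+\dots+f_s$ in which each $f_j$ is a multilinear divisor of a nonzero read-$k$ determinant.*

Only the polynomials $f_j$ have to be multilinear. There is no syntactic condition on the matrices. Theorem 1 covers the three items in the abstract. For the second item, note that a Pfaffian with coefficient matrices of rank two is multilinear, and its square is a read-2 determinant.

We derive Theorem 1 from a statement that mentions no model of computation. For $f\in\mathbb F[x_1,\dots,x_n]$ and $J\subseteq[n]$, view $f$ as a polynomial in the variables indexed by $J$. Its coefficients are polynomials in the other variables. Let $\tau_J(f)$ be the transcendence degree of these coefficients over $\mathbb F$. This is the measure in Kalorkoti's algebraic version [15] of Nechiporuk's lower bound method [14].

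**Definition 1.** *Let $K,a$ be positive integers. A polynomial $f$ is $(K,a)$-tame if it is multilinear and $\tau_J(f)\le K|J|^a$ for every nonempty $J\subseteq[n]$.*

**Theorem 2.** *Fix $K$ and $a$. Over any field there is an explicit hitting set of size $\exp(O(2^{8\sqrt{\log n}}))$ for the $(K,a)$-tame polynomials in $n$ variables.*

The main work lies in the following combinatorial theorem. We identify multilinear monomials with points of $\{0,1\}^n$. A set of points is *$d$-separated* if any two of them have Hamming distance greater than $d$.

**Theorem 3.** *For all $K,a$ there is a constant $C$ with the following property. Suppose the monomials of a $(K,a)$-tame polynomial are $d$-separated, where $d\ge1$. Then every Hamming ball of radius $R$ contains at most $e^{\Lambda R}$ of them, where*
$$\Lambda=\frac{C\cdot240^{\sqrt{\log n}}\log^2n}{d}.$$

Theorem 3 is an analogue of the Moore bound, by which a graph of large girth has few independent cycles. A related result is the theorem of Nelson and van Zwam [16] that proper minor-closed classes of linear codes over a prime field are not asymptotically good. Their proof uses matroid structure theory. Ours does not, and our sets need not be linear.

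We state the limits of these results plainly. The bound is subexponential, not quasi-polynomial, so it does not improve the quasi-polynomial bounds above on their own subclasses. The hidden constants depend on $k,s,K,a$ through Ramsey's theorem. Finally, we do not handle read-$k$ determinants with non-multilinear irreducible factors (see Appendix A).

### 1.2 Techniques

Suppose $f$ vanishes to order $\mu$ at a point. Its lowest-order part there is tame and has degree $\mu$. We choose weights that distinguish any two monomials at distance at most $d=n^{o(1)}$. The monomials of least weight are then $d$-separated, so by Theorem 3 there are at most $2^{\mu/2}$ of them. It follows that moving the point along the curve given by the weights halves the order of vanishing. After $O(\log n)$ such moves the order is zero.

The proof of Theorem 3 has three stages.

- Tameness forces linear relations among monomials that are optimal for a fixed weight function. By Ramsey's theorem, these relations produce two close monomials in any large set of small diameter. This handles a constant ratio of diameter to separation.
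- A random restriction separates the monomials at short range while keeping many of them at long range. This lets us move from one scale to the next, losing a constant factor each time.
- A first induction over scales gives a bound that is polynomial in the ratio of diameter to separation. With it, a second induction needs only $O(\sqrt{\log n})$ steps.

Counting objects of nearly minimum size, one scale at a time, is the idea behind [8, 9]. Destroying a small family of sets by random sampling follows Karger [17]. The role of the alignment property of [1] is played here by tameness, which also survives shifts and restrictions.

Section 2 fixes notation. Section 3 establishes the basic properties of tame polynomials. Sections 4 and 5 contain the Ramsey argument and the random restriction. Section 6 proves Theorem 3, and Section 7 assembles the PIT algorithm.

## 2 Preliminaries

Write $|S-T|$ for the Hamming distance on $\{0,1\}^n$, and $B(S,R)$ for the closed ball of radius $R$ around $S$. For fixed $S$, the distance $|S-T|$ is an affine function of $T\in\{0,1\}^n$. A *subcube* is obtained by fixing some coordinates.

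The *support* of a multilinear polynomial is its set of monomials. For $w\in\mathbb R^n$ and $f\neq0$, the *initial form* $\operatorname{in}_wf$ is the sum of the terms of $f$ whose exponent vector has least $w$-weight. The *multiplicity* $\operatorname{mult}_vf$ of a nonzero $f$ at a point $v$ is the least degree of a monomial of $f(v+x)$. For multilinear $f$, it is the least size of a set $T$ with $\partial_Tf(v)\ne0$, where $\partial_T=\prod_{i\in T}\partial/\partial x_i$.

### 2.1 Three Standard Facts

**Lemma 1** (Sauer, Shelah [18]). *If $\mathcal A\subseteq\{0,1\}^n$ and $|\mathcal A|>(n+1)^c$, then there is a set $I$ of $c+1$ coordinates on which $\mathcal A$ realizes all $2^{c+1}$ patterns.*

**Lemma 2** (Product Ramsey theorem [19]). *For all $r,m,\kappa$ there is an $N$ with the following property. Let $I_1,\dots,I_r$ be sets of size $N$. Color with $\kappa$ colors the tuples $(D_1,\dots,D_r)$, where $D_j\subseteq I_j$ and $|D_j|=m$. Then there are sets $H_j\subseteq I_j$ of size $2m$ such that all tuples with $D_j\subseteq H_j$ for every $j$ have the same color.*

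The next lemma is also well known; see for example [20].

**Lemma 3.** *A nonzero multilinear polynomial $g$ with $s$ monomials has multiplicity at most $\log s$ at $\bar1=(1,\dots,1)$.*

*Proof.* The case $s=1$ is clear. Otherwise, for some $i$ we can write $g=g_0+x_ig_1$ with $g_0,g_1$ nonzero and free of $x_i$. Let $\nu=\operatorname{mult}_{\bar1}g$. Since $g=(g_0+g_1)+(x_i-1)g_1$, both $g_1$ and $g_0+g_1$ have multiplicity at least $\nu-1$, and hence so does $g_0$. One of $g_0,g_1$ has at most $s/2$ monomials, and induction applies to it. □

## 3 Tame Polynomials

Extending the field does not change $\tau_J$. Indeed, algebraic independence of polynomials means linear independence of their power products, and this is unaffected by field extension.

**Lemma 4.** *Let $J\subseteq[n]$.*

1. *If $f$ is a read-$k$ determinant, then $\tau_J(f)\le k^2|J|^2+1$.*
2. *If $g$ divides $f\ne0$, then $\tau_J(g)\le\tau_J(f)+1$.*
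3. *$\tau_J(f+g)\le\tau_J(f)+\tau_J(g)$.*

*Proof.* We may assume that $\mathbb F$ is algebraically closed. Let $\mathbb L=\mathbb F(x_i:i\notin J)$.

For Item 1, assume $f\ne0$. Choose $b\in\mathbb F^J$ such that
$$N=A_0+\sum_{i\notin J}x_iA_i+\sum_{i\in J}b_iA_i$$
is invertible over $\mathbb L$. For $i\in J$, write $A_i=U_iV_i$, where $U_i$ has $k$ columns and $V_i$ has $k$ rows. Form $U$ by placing the $U_i$ side by side, and $V$ by stacking the $V_i$. Let $Y$ be block diagonal with blocks $(x_i-b_i)I_k$. Then
$$f=\det(N+UYV)=\det N\cdot\det(I+YVN^{-1}U).$$
So all coefficients of $f$ are polynomials in $\det N$ and the $k^2|J|^2$ entries of $VN^{-1}U$.

For Item 2, let $\mathbb L_0\subseteq\overline{\mathbb L}$ be the algebraic closure of the field generated over $\mathbb F$ by the coefficients of $f$. Irreducible polynomials over $\mathbb L_0$ stay irreducible over $\overline{\mathbb L}$. Hence $g$ is a scalar in $\overline{\mathbb L}$ times a polynomial with coefficients in $\mathbb L_0$.

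Item 3 is immediate. □

From now on $K$ and $a$ are fixed, "tame" means $(K,a)$-tame, and constants may depend on $K$ and $a$.

**Lemma 5.** *Let $f\neq0$ be tame. Then $\operatorname{in}_wf$ is tame for every $w\in\mathbb R^n$. For every extension $\mathbb E$ of $\mathbb F$ and every $v\in\mathbb E^n$, the polynomial $f(v+x)$ is tame over $\mathbb E$.*

*Proof.* Fix $J$. Each nonzero coefficient of $\operatorname{in}_wf$ is the initial form of the corresponding coefficient of $f$. So it suffices to show that $g_1,\dots,g_s$ are algebraically independent whenever their initial forms are. Let $P\ne0$, and let $P_0$ be its initial form when the $j$th variable is given the weight of $\operatorname{in}_wg_j$. The part of $P(g_1,\dots,g_s)$ of least possible weight is $P_0(\operatorname{in}_wg_1,\dots,\operatorname{in}_wg_s)$, which is nonzero.

The coefficients of $f(v+x)$ are linear combinations of the shifted coefficients of $f$. This gives the second claim. □

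A *tame family* is the support of a nonzero tame polynomial over some field. If $\mathcal F$ is a tame family and $Q$ is a subcube meeting it, then $\mathcal F\cap Q$ is a tame family. To see this, take the initial form for the weights that are $1$ on the coordinates fixed to $0$, $-1$ on those fixed to $1$, and $0$ elsewhere.

Apart from this closure property, the proof of Theorem 3 uses tameness only through the next lemma.

**Lemma 6.** *Let $\mathcal F$ be a tame family and let $J\ne\emptyset$. Let $\omega\in\mathbb R^n$ have entries that are linearly independent over $\mathbb Q$. For each pattern $p\in\{0,1\}^J$ realized by $\mathcal F$, let $\varphi(p)$ be the member of $\mathcal F$ of least $\omega$-weight with that pattern. Then the vectors $\varphi(p)$ span a space of dimension at most $K|J|^a+|J|$ over $\mathbb Q$.*

*Proof.* Let $\mathcal F$ be the support of the tame polynomial $f$. Outside $J$, the vector $\varphi(p)$ is the exponent of the monomial $\operatorname{in}_\omega f_p$, where $f_p$ is the coefficient of $x^p$. Monomials with linearly independent exponents are algebraically independent. By the proof of Lemma 5, so are the corresponding $f_p$. Hence the parts outside $J$ span at most $K|J|^a$ dimensions. The coordinates in $J$ add at most $|J|$. □

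## 4 Finding Two Close Monomials

A *cap* of $\mathcal F$ is a set $\{T\in\mathcal F:\ell(T)\le b\}$, where $\ell$ is a real affine function. The intersection of $\mathcal F$ with a Hamming ball is a cap.

**Lemma 7.** *There is a constant $c$ such that the following holds for every $g>0$. If a cap $\mathcal A$ of a tame family is $g$-separated and has diameter at most $8g$, then $|\mathcal A|\le(n+1)^c$.*

*Proof.* Put $r=16a$ and $q=a+1$. Choose $m$ with $K(rm)^a+rm<m^q$. Let $N$ be given by Lemma 2 for $\kappa=2^{2^{m^r}}$ colors, and let $c=rN$.

Suppose $|\mathcal A|>(n+1)^c$. By Lemma 1, $\mathcal A$ realizes all patterns on a set $I$ of $rN$ coordinates. Partition $I$ into sets $I_1,\dots,I_r$ of size $N$.

Let $\mathcal A=\{T\in\mathcal F:\ell(T)\le b\}$. Perturb the linear part of $\ell$ to a vector $\omega$ whose entries are linearly independent over $\mathbb Q$. Make the perturbation so small that $\ell(T)<\ell(T')$ implies $\omega\cdot T<\omega\cdot T'$ on $\{0,1\}^n$.

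For $i=(i_1,\dots,i_r)\in\prod_jI_j$, consider the members of $\mathcal F$ whose ones in $I$ are exactly $i_1,\dots,i_r$. Let $\varphi(i)$ be the one of least $\omega$-weight. It also minimizes $\ell$ among them, so $\varphi(i)\in\mathcal A$.

Let $D_j\subseteq I_j$ have size $m$, and let $J=\bigcup_jD_j$. Fix the coordinates in $I\setminus J$ to zero and apply Lemma 6. This gives
$$\dim\operatorname{span}\Big\{\varphi(i):i\in\prod_jD_j\Big\}<m^q.\tag{1}$$

List each $D_j$ in increasing order, so that these vectors are indexed by $[m]^r$. Color $(D_1,\dots,D_r)$ by the space of linear relations among them. This subspace of $\mathbb Q^{[m]^r}$ is the annihilator of a set of 0/1 vectors, one for each of the $n$ coordinates. So there are at most $\kappa$ colors. By Lemma 2 there are sets $H_j\subseteq I_j$ of size $2m$ on which the space of relations is always the same space $W$.

Let $h_j^0<h_j^1$ be the two middle elements of $H_j$. Define $\psi:\{0,1\}^r\to\mathcal A$ by
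$$\psi(\varepsilon)=\varphi(h_1^{\varepsilon_1},\dots,h_r^{\varepsilon_r}).$$

**Claim 1.** *Each coordinate of $\psi$ is a real polynomial of degree at most $a$ in $\varepsilon$.*

*Proof.* Fix $A\subseteq[r]$ of size $q$. We show that the mixed difference of $\psi$ in the directions of $A$ vanishes.

Consider the $m^q$ indices in $[m]^r$ that equal $1$ outside $A$. By (1), some nonzero $\gamma\in W$ is supported on them. Choose such an index $p$ with $\gamma_p\ne0$.

For each $j$, fix $p_j-1$ elements of $H_j$ below $h_j^0$ and $m-p_j$ elements above $h_j^1$. Let $D_j(\varepsilon_j)$ consist of these elements and $h_j^{\varepsilon_j}$. Then $h_j^{\varepsilon_j}$ is in position $p_j$, and the elements in the other positions do not depend on $\varepsilon_j$.

The relation $\gamma$ holds for $(D_1(\varepsilon_1),\dots,D_r(\varepsilon_r))$ for every $\varepsilon$. Fix $\varepsilon$ outside $A$, and take the alternating sum of these relations over $\varepsilon_A\in\{0,1\}^A$. An index $p'\ne p$ in the support of $\gamma$ differs from $p$ at some $j\in A$. Its term does not depend on $\varepsilon_j$, so it cancels. What remains is
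$$\gamma_p\sum_{\varepsilon_A}(-1)^{|\varepsilon_A|}\psi(\varepsilon)=0.$$
This proves the claim. □

Hamming distance is squared Euclidean distance. Let $\varepsilon,\varepsilon'$ be independent and uniform, and let $\hat\psi$ denote the vector-valued Fourier coefficients of $\psi$. By Parseval's identity and Claim 1,
$$\sum_{j=1}^r\mathbf E\,|\psi(\varepsilon)-\psi(\varepsilon\oplus e_j)|=4\sum_A|A|\,\|\hat\psi(A)\|_2^2\le4a\sum_{A\ne\emptyset}\|\hat\psi(A)\|_2^2=2a\,\mathbf E\,|\psi(\varepsilon)-\psi(\varepsilon')|.$$
The right side is at most $16ag=rg$. So some two values $\psi(\varepsilon)$ and $\psi(\varepsilon\oplus e_j)$ are at distance at most $g$. They are distinct, since their patterns on $I$ differ. This contradicts the separation of $\mathcal A$. □

## 5 Separating Monomials by Restriction

The two lemmas of this section hold for arbitrary subsets of the cube. The first removes a small set of unwanted points.

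**Lemma 8.** *Let $\mathcal B\subseteq\mathcal A\subseteq\{0,1\}^n$ and $M\ge1$. Suppose $|\mathcal A|\ge M$ and $|\mathcal B|<|\mathcal A|/(2nM)$. Then there is a subcube $Q$ with $|\mathcal A\cap Q|\ge M$ and $\mathcal B\cap Q=\emptyset$.*

*Proof.* Start with the whole cube. As long as some coordinate splits the remaining points of $\mathcal A$ into two parts of size at least $M$, fix that coordinate. Keep a part in which the proportion of points of $\mathcal B$ does not increase.

At the end, in each coordinate fewer than $M$ of the remaining points take the minority value. Every remaining point other than the coordinatewise majority takes the minority value somewhere. So at most $1+nM\le2nM$ points remain. The proportion of $\mathcal B$ among them is less than $1/(2nM)$, so none lies in $\mathcal B$. □

The second lemma says that a set which grows slowly at short range, but is large overall, has a large separated restriction.

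**Lemma 9.** *Let $\mathcal A\subseteq B(S,R)$ be $d$-separated. Let $M\ge1$ and $\lambda,g>0$, and suppose that:*

1. *$|\mathcal A\cap B(T,x)|\le e^{\lambda x}$ for all $T\in\mathcal A$ and $0\le x\le g$;*
2. *$e^{\lambda d}\ge8n^2M$;*
3. *$|\mathcal A|\ge2Me^{4\lambda R}$.*

*Then there is a subcube $Q$ such that $\mathcal A\cap Q$ is $g$-separated and has at least $M$ members.*

*Proof.* Fix each coordinate to its value in $S$, independently, with probability $1-e^{-4\lambda}$. A point $T$ survives with probability $e^{-4\lambda|T-S|}$. Let $X$ be the number of surviving members of $\mathcal A$, and let $Z=\mathbf E X$. By Condition 3, $Z\ge2M$.

Call a survivor *bad* if another survivor lies within distance $g$ of it. Let $X'$ be the number of bad survivors.

Take $T,T'\in\mathcal A$ at distance $x$, named so that $|T'-S|\ge|T-S|$. In each of the $x$ coordinates where they differ, exactly one of them agrees with $S$. In at least $x/2$ of these coordinates it is $T$ that agrees. Hence both survive with probability at most $e^{-4\lambda|T-S|}e^{-2\lambda x}$. Summing over pairs, and using Condition 1 and the separation of $\mathcal A$,
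$$\mathbf E X'\le2Z\sum_{d<x\le\min(g,n)}e^{\lambda x}e^{-2\lambda x}\le2nZe^{-\lambda d}.$$
By Condition 2,
$$\mathbf E[X-2nMX']\ge Z\,(1-4n^2Me^{-\lambda d})\ge Z/2\ge M.$$
So for some outcome $X\ge M$ and $X'<X/(2nM)$. Apply Lemma 8 to the survivors and the bad survivors of this outcome. □

## 6 A Moore Bound for Tame Polynomials

We first extend Lemma 7 to large ratios of diameter to separation, with a polynomial dependence on the ratio. Some care is needed, because an induction uses small balls around points of a cap, and these balls may leave the region where separation is known. We therefore begin with a version that leaves room for this.

### 6.1 Counting with Slack

Let $M_0=(n+1)^c+1$, with $c$ as in Lemma 7.

**Lemma 10.** *Let $\mathcal F$ be a tame family, and let $\ell$ be an affine function that is nonnegative on $\mathcal F$. Write $\mathcal F_Y=\{T\in\mathcal F:\ell(T)\le Y\}$. Let $Y,d>0$, let $h\ge0$ be an integer, and put $\lambda_0=\ln(8n^2M_0)/d$. If $\mathcal F_{2^hY}$ is $d$-separated, then for all $S$ and all $0\le R\le2^{h-1}d$,*
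$$|\mathcal F_Y\cap B(S,R)|\le\exp(10^h\lambda_0R)\le(8n^2M_0)^{20^h}.$$

*Proof.* We use induction on $h$. A ball of radius at most $d/2$ contains at most one member of $\mathcal F_Y$. This settles $h=0$, and in general lets us assume $R>d/2$.

Let $h\ge1$, $g=2^{h-2}d$ and $\lambda=10^{h-1}\lambda_0$. Consider the cap
$$\mathcal A=\Big\{T\in\mathcal F:\ \frac{|T-S|}{R}+\frac{\ell(T)}{Y}\le2\Big\}.$$
Both summands are nonnegative, so
$$\mathcal F_Y\cap B(S,R)\ \subseteq\ \mathcal A\ \subseteq\ \mathcal F_{2Y}\cap B(S,2R).$$
In particular, $\mathcal A$ is $d$-separated and has diameter at most $4R\le8g$. The induction hypothesis, applied with $h-1$ and $2Y$, gives Condition 1 of Lemma 9. Condition 2 holds with $M=M_0$.

Suppose $|\mathcal A|\ge2M_0e^{8\lambda R}$. Lemma 9, with radius $2R$, gives a subcube $Q$ such that $\mathcal A\cap Q$ is $g$-separated and has at least $M_0$ members. But $\mathcal A\cap Q$ is a cap of the tame family $\mathcal F\cap Q$, which contradicts Lemma 7.

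Hence $|\mathcal A|<2M_0e^{8\lambda R}$. Since $e^{2\lambda R}\ge e^{\lambda d}\ge2M_0$, this is at most $e^{10\lambda R}$. □

### 6.2 Removing the Slack

**Lemma 11.** *There is a constant $C_1\geq1$ with the following property. Let $\mathcal F$ be a tame family, let $h\ge0$ be an integer, and let $0\le R\le2^{h-1}g$, where $g>0$. If $\mathcal F\cap B(S,R)$ is $g$-separated, then it has at most $\exp(C_140^h\log^2n)$ members.*

*Proof.* We may assume that $R$ is an integer and $R\le n$. Let $A=2^h$ and $M_1=(8n^2M_0)^{20^h}+1$. For an integer $u\ge0$, let $N(u)=|\mathcal F\cap B(S,R-u)|$, which is zero for $u>R$. Define
$$u_0=0,\qquad u_{j+1}=u_j+1+\lfloor u_j/A\rfloor.$$
Then $u_1=1$ and $u_{j+1}\ge(1+1/A)u_j$. So $u_L>n$ for $L=\lceil A\log n\rceil+2$.

We show that $N(0)<(2nM_1)^L$. This suffices, because $L\ln(2nM_1)=O(40^h\log^2n)$.

Suppose not. Since $N(u_L)=0$, there is a least $j<L$ with
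$$N(u_{j+1})<N(u_j)/(2nM_1).$$
By minimality, $N(u_j)\ge N(0)(2nM_1)^{-j}\ge M_1$. Lemma 8 gives a subcube $Q$ such that the tame family $\mathcal F'=\mathcal F\cap Q$ has at least $M_1$ members in $B(S,R-u_j)$, and none in $B(S,R-u_{j+1})$. Put
$$\ell(T)=|T-S|-(R-u_{j+1}+1),\qquad Y=\frac{u_j+1/2}{A}.$$
The function $\ell$ is integral and nonnegative on $\mathcal F'$. We make two observations.

- A member of $\mathcal F'\cap B(S,R-u_j)$ has $\ell\le u_{j+1}-u_j-1\le Y$. So $\mathcal F'_Y\cap B(S,R)$ has at least $M_1$ members.
- A member of $\mathcal F'_{AY}$ has $\ell\le u_j$, and therefore $|T-S|\le R-u_{j+1}+1+u_j\le R$. So $\mathcal F'_{AY}$ is $g$-separated.

Together they contradict Lemma 10, applied with $d=g$. □

### 6.3 Proof of Theorem 3

Let $\mathcal F$ be a $d$-separated tame family. Put
$$h=\lceil\sqrt{\log n}\,\rceil+1,\qquad M=\exp(C_140^h\log^2n)+1,$$
$$\lambda_j=6^j\,\frac{\ln(8n^2M)}{d},\qquad g_j=2^{(h-1)j}\cdot\frac d2.$$
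We show by induction on $j$ that
$$|\mathcal F\cap B(S,R)|\le e^{\lambda_jR}\quad\text{for all }S\text{ and all }0\le R\le g_j.\tag{2}$$
For $R\le d/2$ the ball contains at most one member. This settles $j=0$.

Assume (2) for $j$. Let $d/2<R\le g_{j+1}=2^{h-1}g_j$, and let $\mathcal A=\mathcal F\cap B(S,R)$. Conditions 1 and 2 of Lemma 9 hold with $\lambda=\lambda_j$ and $g=g_j$.

If $|\mathcal A|\ge2Me^{4\lambda_jR}$, then for some subcube $Q$ the set $(\mathcal F\cap Q)\cap B(S,R)$ is $g_j$-separated and has at least $M$ members. This contradicts Lemma 11. Hence
$$|\mathcal A|<2Me^{4\lambda_jR}\le e^{6\lambda_jR},$$
where we used $e^{2\lambda_jR}\ge e^{\lambda_jd}\ge2M$. This proves (2) for $j+1$.

Finally, $(h-1)h\ge\log n+1$ and $d\ge1$, so $g_h\ge n$. Thus (2) with $j=h$ holds for every radius. Moreover,
$$\lambda_h=O\big(6^h\cdot40^h\log^2n\big)/d=O\big(240^{\sqrt{\log n}}\log^2n\big)/d.\qquad\square$$

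## 7 A Multiplicity Theorem and the PIT Algorithm

Let $C$ be the constant of Theorem 3, and put
$$d=\big\lceil3C\cdot240^{\sqrt{\log n}}\log^2n\big\rceil.$$
For this $d$ we have $\Lambda\le1/3<(\ln2)/2$.

We use the usual Vandermonde weights. Choose a prime $p$ with $n<p\le2n$. Let $\beta=2dp$, and define
$$w_i=\sum_{j=0}^{d-1}(i^j\bmod p)\,\beta^j\qquad(i\in[n]).$$
Then $0\le w_i<\beta^d$.

**Lemma 12.** *Any set of points of $\{0,1\}^n$ of equal $w$-weight is $d$-separated.*

*Proof.* Let $z\in\{0,\pm1\}^n$ have at most $d$ nonzero entries, and suppose $w\cdot z=0$. The integers $c_j=\sum_iz_i(i^j\bmod p)$ satisfy $|c_j|<\beta$ and $\sum_jc_j\beta^j=0$. Hence they all vanish. So $\sum_iz_ii^j\equiv0\pmod p$ for $0\le j<d$. Any $d$ or fewer columns of this Vandermonde system are independent modulo $p$, so $z=0$. □

Write $t^w=(t^{w_1},\dots,t^{w_n})$.

**Theorem 4.** *Let $f\ne0$ be tame over $\mathbb F$, let $\mathbb E$ be an extension of $\mathbb F$, and let $v\in\mathbb E^n$. Let $u,t$ be new indeterminates. Then, over $\mathbb E(u,t)$,*
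$$\operatorname{mult}_{v+ut^w}f\le\tfrac12\operatorname{mult}_vf.$$

*Proof.* Let $\mu=\operatorname{mult}_vf$. Let $f_0$ be the homogeneous part of degree $\mu$ of $f(v+x)$, and let $f_1=\operatorname{in}_wf_0$. The polynomial $f_0$ is the initial form of $f(v+x)$ for the all-ones weights. So $f_1$ is tame, by Lemma 5.

The support of $f_1$ lies in $B(\bar0,\mu)$, and it is $d$-separated by Lemma 12. By Theorem 3, it has at most $e^{\mu/3}\le2^{\mu/2}$ members. By Lemma 3, there is a set $T$ with $|T|\le\mu/2$ and $\partial_Tf_1(\bar1)\ne0$.

Let $\rho$ be the common $w$-weight of the monomials of $f_1$. In $(\partial_Tf)(v+ut^w)$, the coefficient of $u^{\mu-|T|}$ is $(\partial_Tf_0)(t^w)$. In the latter, the coefficient of $t^{\rho-w(T)}$ is $\partial_Tf_1(\bar1)$, which is nonzero. So $\partial_Tf$ does not vanish at $v+ut^w$. □

Let $m=\lfloor\log n\rfloor+1$, and define the generator $G=(G_1,\dots,G_n)$ by
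$$G_i(u_1,t_1,\dots,u_m,t_m)=\sum_{j=1}^mu_j\,t_j^{w_i}.$$

*Proof of Theorem 2.* Let $f\ne0$ be tame. Its multiplicity at $\bar0$ is at most $n$. Applying Theorem 4 $m$ times shows that its multiplicity at $G$ is at most $n/2^m<1$. That is, $f(G)\not\equiv0$.

The polynomial $f(G)$ has $2m$ variables, and degree at most $n\beta^d$ in each. Let $V$ be any set of $n\beta^d+1$ field elements, taken from an extension if necessary. Then $f(G)$ does not vanish on all of $V^{2m}$ [21]. So $G(V^{2m})$ is a hitting set. The logarithm of its size is
$$O(md\log\beta)=O\big(240^{\sqrt{\log n}}\log^4n\big)=O\big(2^{8\sqrt{\log n}}\big).$$
The set can be listed in time polynomial in its size. □

*Proof of Theorem 1.* The sum $f=f_1+\dots+f_s$ is multilinear. By Lemma 4, $\tau_J(f)\le s(k^2|J|^2+2)$ for every $J$. So $f$ is $(s(k^2+2),2)$-tame, and Theorem 2 applies. □

The identity test evaluates the black box on $G(V^{2m})$ and reports that $f\equiv0$ if all values are zero. It uses neither the matrices nor their dimension.

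## A Beyond Multilinear Polynomials

The map $f\mapsto f(G)$ is a ring homomorphism into a domain. So $G$ also preserves the nonzeroness of arbitrary products of tame polynomials. By Lemma 4, this covers every read-$k$ determinant whose irreducible factors are all multilinear. Such a determinant has degree at most $k$ in each variable, so it suffices to enlarge $V$ by a factor of $k$.

The transcendence bounds of Lemma 4 hold for all read-$k$ determinants. The essential use of multilinearity comes afterwards. Fixing an exponent to $0$ or $1$ amounts to taking an initial form, and the distance to a fixed monomial is an affine function. Both facts fail when an exponent can lie strictly between its extreme values, and Sections 4 to 6 depend on both. We leave open whether all read-$k$ determinants have hitting sets of size $2^{n^{o(1)}}$.

We also leave open whether the factor $240^{\sqrt{\log n}}$ in Theorem 3 can be replaced by a power of $\log n$. If it can, the argument of Section 7 gives quasi-polynomial hitting sets for all tame polynomials.
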